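\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}
\def\com#1{\quad{\textrm{#1}}\quad}

\begin{document}

\title{Breakdown of Classical Solutions of Hyperbolic Systems\\ with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the smallness assumption from John's breakdown theorem.  For a
genuinely nonlinear $n\times n$ system of conservation laws with a strictly
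convex entropy, all nonconstant data of finite variation with equal end
states lead to breakdown in finite time.  Examples show that this is false
without the entropy.  For arbitrary end states, we show that a global
classical solution either converges to a shock-free Riemann solution or
contains a wave which runs to the boundary of the state space.  For the
compressible Euler equations with data of finite variation, the only global
classical solutions of finite acoustic energy are the stationary ones.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for a quasilinear system on the line,
\beq
  u_t+A(u)\,u_x=0,\quad u(x,0)=u_0(x),\quad u\in\Omega\subset\R^n,
\label{sys}
\eeq
where $n\ge2$, $\Omega$ is open and $A$ is smooth.  The main case is that of
conservation laws, $A=Df$.  In 1974, John~\cite{John} proved that if the
system is strictly hyperbolic and genuinely nonlinear, then every
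\emph{sufficiently small} nontrivial compactly supported perturbation of a
constant state breaks down in finite time.  His theorem was extended by
Liu~\cite{Liu79}, H\"ormander~\cite{Hor} and Li, Zhou and Kong~\cite{LZK}.
In all of these works, smallness ensures that the different wave families
separate before any of them has time to steepen.

Large data can be treated for $2\times2$ systems by means of Riemann
invariants~\cite{Lax64,CPZ}.  For $n\ge3$, interactions create new waves and
can turn a compression into a rarefaction.  The large data results known to
us therefore need special data: large averages~\cite{Sid}, closeness to a
simple wave~\cite{YZ}, or, for gas dynamics and related systems, a
compression exceeding a threshold set by the entropy
profile~\cite{Chen,CYZ,CPZ,CCZ}.  Chen and Young~\cite{CY} list breakdown for
general large data as an open problem.  For the Euler equations with monotone
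entropy and data which are constant near $\pm\infty$, they prove that a global
solution either stops interacting or develops a vacuum as $t\to\infty$.

In this paper we solve the breakdown problem for localized data of any size,
and we obtain an alternative of the Chen--Young type for general systems.  By
a {\bf\emph{shock-free solution}} we mean a $C^1$ solution on
$\R\times[0,\infty)$ whose values on each strip $\R\times[0,T]$ lie in a
compact subset of $\Omega$.  No bound uniform in time is assumed.  For a
symmetrizable system with data bounded in $C^1$, the absence of such a
solution means that in finite time either the gradient blows up or the state
leaves every compact subset of $\Omega$~\cite{Daf}.  Throughout, $u_0$ has
finite total variation, of arbitrary size, and $u_\pm=u_0(\pm\infty)$.

An {\bf\emph{energy}} at a state $\bar u$ is a $C^1$ function $\eta$ on
$\Omega$, with a flux $q$, such that
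\beq
  D\eta\,A=Dq,\qquad \eta(\bar u)=0,\qquad \eta(u)>0\ \text{ for }u\ne\bar u.
\label{energy}
\eeq
A system of conservation laws with a strictly convex entropy has an energy at
every state: subtract the tangent plane from the entropy.  The $i$-th field
is {\bf\emph{nonlinear at $\bar u$}} if its speed $\lambda_i$ is not constant
on any arc of the $i$-wave curve having $\bar u$ as an endpoint.  This is
weaker than genuine nonlinearity at $\bar u$.

\begin{thm}
Suppose that $A(\bar u)$ has $n$ distinct real eigenvalues and that there is
an energy at $\bar u$.  If every field is nonlinear at $\bar u$, the only
shock-free solution with $u_-=u_+=\bar u$ is the constant.  Otherwise there
are nonconstant ones.
\end{thm}

Apart from the energy, all hypotheses are imposed at the background state,
just as in the small data theory.  Eigenvalues may cross, and genuine
nonlinearity may fail, elsewhere in the range of the data.  The energy cannot
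be omitted.  The genuinely nonlinear system $z_t+(\ii/\bar z)_x=0$,
$z\in\mathbb C\setminus\{0\}$, has a nonconstant global smooth solution equal
to $1$ for large $|x|$.

For general end states we allow also {\bf\emph{material}} fields.  These are
linearly degenerate fields which, like the entropy field of a gas, are
measured by a transported quantity.

\begin{thm}
Suppose that the system is strictly hyperbolic and each field is nonlinear or
material.  A shock-free solution either contains an outgoing wave which
leaves every compact subset of $\Omega$, or else has uniformly bounded
variation and finite total interaction, and converges to a Riemann solution
without shocks.
\end{thm}

Thus two states are the end states of a shock-free solution with relatively
compact range if and only if they can be joined by rarefactions and contacts.
For weak solutions of \emph{small} variation, convergence to the Riemann
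solution is due to Liu~\cite{Liu77}.

When one field is material, its traveling waves are shock-free.  There is
nothing else.

\begin{thm}
Suppose that there is an energy at $\bar u$, that one field is material with
a complete wave curve through $\bar u$, and that the others are nonlinear at
$\bar u$.  Then every shock-free solution whose data equal $\bar u$ for large
$|x|$ is a traveling wave of the material field.
\end{thm}

This applies, for instance, to coplanar magnetohydrodynamics.  For the Euler
equations of a polytropic gas we can dispense with compact support, and the
entropy profile need not be monotone.

\begin{thm}
The Euler equations have no shock-free solution if the Riemann problem for the
end states produces a shock.  A shock-free solution comes arbitrarily close to
vacuum if and only if that Riemann problem produces a vacuum.  If the velocity
and pressure differ from constants by $L^2$ functions, the solution is
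shock-free only if it is stationary.
\end{thm}

In particular no compression threshold is needed for disturbances of finite
energy.  The non-breaking waves studied by Temple and Young~\cite{TY} and by
Ketcheson and Russo~\cite{KR} live on periodic entropy profiles, which have
infinite variation on the line.

The proofs use no Riccati equation.  If $u$ has finite variation along a
characteristic, that characteristic has a limiting state and a limiting speed.
Characteristics of one family do not cross, so their limiting speeds are
ordered, and the outgoing wave is a rarefaction.  Since a rarefaction is
monotone, its last portion is weak.  This supplies enough smallness to run an
interaction estimate sideways, with data at $t=\infty$, and so to reach the
next family.  We thus pass from $x=-\infty$ to $x=+\infty$ along $t=\infty$,
going around the region where strong waves interact.

The quadratic estimate behind this argument is that of Glimm~\cite{Glimm}, in
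the form for smooth solutions found in~\cite{John,Sch,Hor}.  Our
Lemma~\ref{triangle} is a quantitative version of the classical fact that a
wave adjacent to a constant state is simple~\cite{Lax57}.  Sideways evolution
is used to construct solutions in~\cite{CY,TY}.

\setcounter{thm}{0}
\section{Characteristics and Wave Strengths}

\subsection{Wave curves}

Let $\Omega_0\subset\Omega$ be the open set on which $A$ has distinct real
eigenvalues $\lambda_1<\dots<\lambda_n$.  There we denote the spectral
projections by $\Pi_i$ and the unit eigenvectors, defined up to sign, by
$r_i$.  An $i$-wave curve is an integral curve of $r_i$ in $\Omega_0$,
parameterized by arclength.

\begin{definition}
The $i$-th field is \emph{nonlinear} if $\lambda_i$ is not constant on any arc
of an $i$-wave curve.  It is \emph{material} if $\lambda_i$ is constant on each
$i$-wave curve and there are smooth functions $S$ and $\mu$ on $\Omega$ with
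$DS\,A=\mu\,DS$ on $\Omega$ and $DS\,r_i\ne0$ on $\Omega_0$.  A wave curve
$\cC$ of a material field is \emph{complete} if $S(\cC)=S(\Omega)$.
\end{definition}

In a shock-free solution, $S(u)$ is transported with speed $\mu(u)$.  Hence the
range and the total variation of $S(u(\cdot,t))$ do not depend on $t$.

A \emph{shock-free Riemann solution} consists of states $u^0,\dots,u^n$ and
arcs of $i$-wave curves from $u^{i-1}$ to $u^i$, possibly reduced to points,
along which $\lambda_i$ is strictly increasing if the field is nonlinear
(a rarefaction) and constant if it is material (a contact).  We write
$\cR(x/t)$ for the corresponding self-similar function.  It equals $u^i$
between the speeds $\lambda_i(u^i)$ and $\lambda_{i+1}(u^i)$, satisfies
$\cR(\lambda_i(w))=w$ for $w$ on an $i$-rarefaction arc, and is continuous
except at contacts.

\subsection{Wave strengths}

Fix a shock-free solution $u$, an open set $\cO\subset\Omega_0$, and smooth
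functions $\lambda_1<\dots<\lambda_n$ on all of $\Omega$ which agree with the
eigenvalues on $\cO$.  If $\Omega_0=\Omega$ we may take $\cO=\Omega$.  If $\cO$
is relatively compact in $\Omega_0$, we use the bounded functions
\beq
  \chi\,\lambda_i+(1-\chi)\,i,\qquad
  \chi\in C_c^\infty(\Omega_0;[0,1]),\quad \chi=1\text{ on }\cO.
\label{cutoff}
\eeq
An $i$-characteristic is a solution of $dx/dt=\lambda_i(u)$.  These curves
exist for all $t\ge0$.  We shall use equation \eqref{sys} along them only at
points where $u\in\cO$.

Let $X_i(x,t)$ be the initial position, or \emph{label}, of the
$i$-characteristic through $(x,t)$.  Then $X_i$ is $C^1$ and
$dX_i=\partial_xX_i\,(dx-\lambda_i\,dt)$, with $\partial_xX_i>0$.  It is
convenient to set $X_0=t$ and $X_{n+1}=-t$.  Along a $j$-characteristic, as $t$
increases,
\beq
  X_i\ \text{is strictly increasing if } i<j,
  \ \text{and strictly decreasing if } i>j.
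\label{mono}
\eeq
A \emph{polygon} is a subset of the half-plane $t\ge0$ defined by upper and
lower bounds on some of $X_0,\dots,X_{n+1}$.  It meets each characteristic and
each horizontal line in an interval.

Where $u\in\cO$, equation \eqref{sys} says that
\beq
  \Pi_i(u)\,du=m_i\,dX_i,\com{where} m_i=\Pi_i(u)\,u_x/\partial_xX_i .
\label{density}
\eeq
For a polygon $D$ with $u(D)\subset\cO$, define the wave strengths and the
amount of interaction by
\begin{gather*}
  V_i(D)=\int_{X_i(D)}\ \sup_{D\cap\{X_i=a\}}|m_i|\;da,\qquad
  V(D)=\sum_iV_i(D),\\
  Q(D)=\iint_D\ \sum_{j<k}(\lambda_k-\lambda_j)\,
      |\Pi_ju_x|\,|\Pi_ku_x|\;dx\,dt .
\end{gather*}

\begin{lemma}
\label{glimm}
Let $D$ be a polygon on which $u$ takes values in a compact set
$K\subset\cO$.  The variation of $u$ along any characteristic or horizontal
segment in $D$ is at most $V(D)$, and, with $C=C(K)$,
\beq
  Q(D)\le\sum_{j<k}V_j(D)\,V_k(D),\qquad
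  \int_{X_i(D)}\osc_{D\cap\{X_i=a\}}m_i\;da\le C\,Q(D).
\label{QV}
\eeq
If a $C^1$ arc $\Gamma\subset D$ meets every $i$-characteristic which meets
$D$, then
\beq
  V_i(D)\le C\,\Var_\Gamma u+C\,Q(D).
\label{transv}
\eeq
\end{lemma}

\begin{proof}
The first statement holds because $du=\sum m_i\,dX_i$ and each $X_i$ is
monotone along the segment.  Next,
\[
  Q(D)=\sum_{j<k}\iint_D|m_j|\,|m_k|\,|dX_j\wedge dX_k| .
\]
The map $(X_j,X_k)$ is injective by \eqref{mono}, so changing variables gives
the first inequality of \eqref{QV}.

Let $\theta_i=\Pi_i(u)\,du$, a smooth vector-valued $1$-form on $\cO$.
Pull-back by a $C^1$ map commutes with the exterior derivative in the sense of
distributions, as one sees by smoothing the map.  Working in the coordinates
$(X_i,t)$, we get from \eqref{density}
\[
  \partial_tm_i\;dt\wedge dX_i=\sum_{j<k}d\theta_i(m_j,m_k)\;dX_j\wedge dX_k .
\]
The right side is continuous, so $m_i$ is $C^1$ along each $i$-characteristic.
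Integrating absolute values over $D$ gives the second inequality of
\eqref{QV}.  This implies \eqref{transv}, since
$\int_\Gamma|m_i|\,|dX_i|\le C\Var_\Gamma u$.
\end{proof}

\subsection{Characteristic triangles}

Let $P$ and $P'$ lie on the $i$-characteristic with label $a$, with $P'$ later
than $P$.  For $b\ge a$ define
\begin{align*}
  W_b(P)&=\{a\le X_i\le b,\ X_{i+1}\le X_{i+1}(P)\},\\
  \Delta_b&=W_b(P)\cap\{X_{i-1}\le X_{i-1}(P')\}.
\end{align*}
We allow $b=\infty$ in the first definition.  The compact set $\Delta_b$ is a
triangle with left side $PP'$, cut off at the label $b$.  Its \emph{bottom} is
the side on which $X_{i+1}=X_{i+1}(P)$, and its \emph{top} is the side on which
$X_{i-1}=X_{i-1}(P')$.  The top is horizontal if $i=1$, and the bottom is
horizontal if $i=n$.

By \eqref{mono}, each $i$-characteristic in $\Delta_b$ runs from the bottom to
the top.  Each $j$-characteristic with $j\ne i$, followed backward if $j>i$ and
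forward if $j<i$, remains in $\Delta_b$ until it meets $PP'$.  Indeed, in that
direction $X_i$ decreases and $X_{i\pm1}$ do not increase.

\begin{lemma}
\label{triangle}
For each compact $K\subset\cO$ there are $\delta_0>0$ and $C_0\ge1$ with the
following property.  Let $u(P)\in K$ and $0<\delta\le\delta_0$.  Suppose that
$\epsilon:=\Var_{PP'}u\le\delta$, and that the variation of $u$ along
\emph{either} the bottom \emph{or} the top of $\Delta_b$ is at most $\delta$.
Then for $D=\Delta_b$ we have $u(D)\subset\cO$ and
\beq
  \sup_D|u-u(P)|\le C_0\,\delta,\qquad V(D)\le C_0\,\delta,\qquad
  \sum_{j\ne i}V_j(D)\le C_0\,\epsilon .
\label{tri}
\eeq
If the hypotheses hold for all sufficiently late $P'$, then \eqref{tri} holds
for $D=W_b(P)$, where $\epsilon$ is now the variation of $u$ along the
characteristic after $P$.
\end{lemma}

\begin{proof}
Choose $\rho>0$ so that the closed $\rho$-neighborhood of $K$ lies in $\cO$,
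and so that on each closed ball of radius $\rho$ centered in $K$, the ranges of
the $\lambda_j$ are separated by some $c_0>0$.  Suppose that for some
$b'\in[a,b]$,
\beq
  |u-u(P)|\le\rho\ \text{ on }\Delta_{b'},\com{and} Q(\Delta_{b'})\le\delta .
\label{boot}
\eeq
Apply \eqref{transv} on $\Delta_{b'}$, using $PP'$ for the families $j\ne i$
and the bottom or top for the family $i$.  This gives $V\le C_1\delta$, and
hence $Q\le C_1^2\delta^2$.  Each point is joined to $PP'$ by a characteristic,
so also $|u-u(P)|\le(1+C_1)\,\delta$.  For small $\delta_0$, both inequalities
in \eqref{boot} are therefore strict.

Now \eqref{boot} holds for $b'=a$, since $\Delta_a=PP'$.  The compact sets
$\Delta_{b'}$ and their areas vary continuously with $b'$, because $X_i$ is
strictly monotone on the characteristics joining their points to $PP'$.  Thus
\eqref{boot} holds up to $b'=b$, which proves the first two estimates.  If
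$V'=\sum_{j\ne i}V_j$, then $Q\le V'\,V$, so \eqref{transv} gives
$V'\le C\epsilon+C\delta\,V'$.  The third estimate follows.  We decrease
$\delta_0$ so that $C_0\delta_0<\rho$.

For the last statement it suffices to show that the triangles exhaust $W_b(P)$
as $t(P')\to\infty$.  This is clear if $i=1$.  If $i>1$, suppose that a fixed
$i$-characteristic meets the top at time $t$.  The speeds are separated in
$\Delta_b$, so at that time its distance from the characteristic $a$ is at
least $c_0\,(t(P')-t)$.  Hence $t$ cannot remain bounded.
\end{proof}

We also need the familiar version with data on a horizontal line.  The forward
and backward domains of determinacy of $[c,d]\times\{T\}$ are
\[
  \{t\ge T,\ X_n\ge X_n(c,T),\ X_1\le X_1(d,T)\}
\]
and
\[
  \{t\le T,\ X_1\ge X_1(c,T),\ X_n\le X_n(d,T)\}.
\]

\begin{lemma}
\label{cauchy}
Suppose that $u$ has variation at most $\delta\le\delta_0$ on a horizontal
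interval, possibly unbounded, containing a point $P$ with $u(P)\in K$.  Then the
first two estimates of \eqref{tri} hold on both of its domains of determinacy.
\end{lemma}

\begin{proof}
Every characteristic in such a domain reaches the interval without leaving the
domain.  For a bounded interval, repeat the preceding proof, cutting off at a
variable time instead of a variable label, and adjusting $\delta_0$ and $C_0$
if necessary.  Unbounded intervals follow by exhaustion.
\end{proof}

In particular, if $u_\pm\in\cO$, then $u$ is close to $u_-$ on $\{X_1\le a\}$ for
$a$ near $-\infty$, and close to $u_+$ on $\{X_n\ge b\}$ for $b$ near $+\infty$,
and $V$ is small on both sets.

\section{Outgoing Waves}

We call a characteristic, or its label, {\bf\emph{quiet}} if $u$ has finite
variation along it and its limit as $t\to\infty$ lies in $\cO$.  For a quiet
$i$-label $a$ we denote this limit by $U_i(a)$.

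\begin{lemma}
\label{strip}
The set of quiet $i$-labels is open.  Let $[a,b]$ consist of quiet $i$-labels,
and set $\Sigma_T=\{a\le X_i\le b,\ t\ge T\}$.  Then:
\begin{enumerate}[(a)]
\item No characteristic of another family remains in $\Sigma_0$ for all large
  times.
\item As $T\to\infty$, we have $\sup_{\Sigma_T}|u-U_i(X_i)|\to0$,
\[
  V_i(\Sigma_T)\to\Var_{[a,b]}U_i,\com{and} V_j(\Sigma_T)\to0
  \ \text{ for } j\ne i.
\]
\item On $[a,b]$ we have $U_i=\Gamma\circ\sigma$, where $\Gamma$ is an $i$-wave
  curve and $\sigma$ is absolutely continuous.  The function $\lambda_i(U_i)$ is
  non-decreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be quiet, let $K\subset\cO$ be a compact neighborhood of $U_i(a)$, and
put $\delta=\delta_0/C_0$.  Choose $P$ on the characteristic so late that after
$P$, the state stays in $K$ and has variation at most $\delta$.  For $b>a$ close
to $a$, the bottom of $W_b(P)$ reaches the label $b$ and carries variation at
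most $\delta$.  Lemma~\ref{triangle} then gives \eqref{tri} on $W_b(P)$.  Hence
all labels in $[a,b]$ are quiet.  Also (a) holds for this strip, since the
ranges of the different speeds are separated on $W_b(P)$.

Next let $P_1$ be a later point on the characteristic $a$.  The variation along
the bottom of $W_b(P_1)$ is at most $V(W_b(P))\le\delta_0$, so
Lemma~\ref{triangle} applies again, with $\epsilon\to0$ as $t(P_1)\to\infty$.  By
(a), the set $W_b(P_1)$ contains $\Sigma_T$ for large $T$.  Thus
$V_j(\Sigma_T)\to0$ for $j\ne i$.

The reflection $x\mapsto-x$ gives the same conclusions to the left of $a$, so
the set of quiet labels is open.  Any compact interval of quiet labels is
covered by finitely many of these one-sided intervals.  As $X_i$ is monotone
along other characteristics, (a) holds for the whole interval.  Moreover, for
large $T$ the set $u(\Sigma_T)$ is relatively compact in $\cO$ and
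$V(\Sigma_T)<\infty$, while $V_j(\Sigma_T)\to0$ for $j\ne i$.

By \eqref{QV}, $Q(\Sigma_T)\to0$.  Therefore $m_i$, as a function of the label,
converges in $L^1(a,b)$ to some $m_\infty$ as $t\to\infty$, and
$V_i(\Sigma_T)\to\|m_\infty\|_{L^1}$.  At time $T$, the derivative of $u$ with
respect to the label differs from $m_i$ by at most $\sum_{j\ne i}V_j(\Sigma_T)$ in
$L^1(a,b)$.  Hence $u\to U_i$ in $W^{1,1}(a,b)$, and $U_i'=m_\infty$.  This proves
(b).

Passing to the limit in $m_i=\Pi_i(u)\,m_i$ shows that $U_i'$ is parallel to
$r_i(U_i)$, so $U_i$ moves along one wave curve.  Finally, $\lambda_i(U_i)$ is
the limit of $x/t$ along the characteristic.  It is non-decreasing in the label
because $i$-characteristics do not cross.
\end{proof}

The next lemma takes us from one family to the next.  Here the strength of the
$i$-wave is measured at $t=\infty$.

\begin{lemma}
\label{wedge}
Let $[a,\beta)$ consist of quiet $i$-labels, where $\beta$ is either infinite or
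not quiet.  Let $P$ lie on the characteristic $a$, with $u(P)\in K$.  Suppose
that $\Var_{[a,\beta)}U_i$ and the variation of $u$ along this characteristic
after $P$ are both less than $\delta\le\delta_0$.  Then on the whole wedge
$W=W_\infty(P)$ we have
\[
  |u-u(P)|\le C_0\,\delta,\qquad V(W)\le C_0\,\delta,\com{and} X_i<\beta .
\]
\end{lemma}

\begin{proof}
Fix $b\in(a,\beta)$.  By Lemma~\ref{strip}(b), there is $T$ such that
$V(\Sigma_T)<\delta$ for the strip over $[a,b]$.  For late $P'$, the top of
$\Delta_b$ lies in $\Sigma_T$.  This is clear if $i=1$.  If $i>1$, the maximum of
$X_{i-1}$ on $\Sigma_0\cap\{t\le T\}$ is attained at the upper right corner.  By
Lemma~\ref{strip}(a), the $(i-1)$-characteristic through that corner reaches the
$i$-characteristic $a$, and any later $P'$ will do.  So the variation along the
top is less than $\delta$, and Lemma~\ref{triangle} gives the two estimates on
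$W_b(P)$.  Letting $b\to\beta$, we obtain them on $W\cap\{X_i<\beta\}$.

Suppose that $W$ contains a point with $X_i\ge\beta$.  Then the characteristic
$\beta$ meets $W$, and by \eqref{mono} it lies in the interior of $W$ from some
time $t_1$ on.  The characteristics with labels just below $\beta$ then also lie
in $W$ for $t\ge t_1$.  By continuity of $u$ and lower semicontinuity of the
variation, $u$ has finite variation along the characteristic $\beta$, and its
limit is within $C_0\delta$ of $u(P)$.  Thus $\beta$ is quiet, a contradiction.
\end{proof}

\paragraph{Construction of the outgoing waves}
Assume that $u_\pm\in\cO$, and put $u^0=u_-$.  By an \emph{outgoing $i$-wave
from $u^{i-1}$} we mean an interval $I_i=(\alpha_i,\beta_i)$ of quiet $i$-labels,
with $\beta_i$ infinite or not quiet, such that $U_i$ has finite variation near
$\alpha_i$ and $U_i(\alpha_i+)=u^{i-1}$.  By Lemma~\ref{strip}(c), $U_i$ then lies
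on the $i$-wave curve through $u^{i-1}$.  Lemma~\ref{cauchy} provides an outgoing
$1$-wave from $u^0$, with $\alpha_1=-\infty$.

We say that the $i$-wave {\bf\emph{terminates}} if $U_i$ has finite variation on
$I_i$ and $u^i:=U_i(\beta_i-)$ lies in $\cO$.  In that case, given a small
$\delta$, we may apply Lemma~\ref{wedge} at any label $b_i\in I_i$ close enough
to $\beta_i$ and any late enough point $P_i$ on that characteristic.  We get a
wedge $W^i=W_\infty(P_i)$ with
\beq
  \sup_{W^i}|u-u^i|+V(W^i)\le C\delta ,
\label{Wi}
\eeq
where $C$ does not depend on $\delta$.

If $i<n$, this produces an outgoing $(i+1)$-wave from $u^i$.  Let $\alpha_{i+1}$ be
the limit of the decreasing function $X_{i+1}$ along the $i$-characteristic
$b\in I_i$.  This limit is independent of $b$.  Indeed, if $b<b'$, the
characteristic $b'$ lies to the right of $b$, so its limit is no smaller; and by
Lemma~\ref{strip}(a) every $(i+1)$-characteristic crossing $b$ also crosses $b'$,
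so its limit is no larger.  Now each $(i+1)$-characteristic with label in
$(\alpha_{i+1},X_{i+1}(P_i)]$ enters $W^i$ and stays there.  By \eqref{Wi} these
labels are quiet, and on this interval $U_{i+1}$ has variation at most $C\delta$
and is within $C\delta$ of $u^i$.  Since $\delta$ is arbitrary,
$U_{i+1}(\alpha_{i+1}+)=u^i$.  We take for $I_{i+1}$ the largest open interval of
quiet labels with left endpoint $\alpha_{i+1}$.

The construction continues for as long as the waves terminate.

\begin{lemma}
\label{cover}
Suppose that all $n$ outgoing waves terminate.  Then $u^n=u_+$.  For each small
$\delta$, a half-plane $\{t\ge T\}$ is covered by polygons $W^0,\dots,W^n$
satisfying \eqref{Wi}, together with strips $\{a_i\le X_i\le b_i\}$, where
$[a_i,b_i]\subset I_i$.  In particular,
\beq
  \limsup_{t\to\infty}\ \Var u(\cdot,t)\le\sum_{i=1}^n\Var_{I_i}U_i .
\label{limTV}
\eeq
If every $U_i$ is constant, then $u$ is constant.
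\end{lemma}

\begin{proof}
Use Lemma~\ref{cauchy} to choose $a_1\in I_1$ so that $W^0=\{X_1\le a_1\}$
satisfies \eqref{Wi}.  Given $a_i$, choose $b_i>a_i$ and $P_i$ as above and put
$a_{i+1}=X_{i+1}(P_i)$.  Then
\[
  W^i=\{X_i\ge b_i,\ X_{i+1}\le a_{i+1}\},\qquad i=1,\dots,n .
\]
A point in none of our sets satisfies, successively, $X_1>a_1$, $X_1>b_1$,
$X_2>a_2$, and so on up to $X_{n+1}>a_{n+1}$, which means $t<t(P_n)$.  This proves
the covering.  Each set meets a horizontal line in a closed interval, so
\eqref{limTV} follows from \eqref{Wi} and Lemma~\ref{strip}(b).  The set $W^n$
contains horizontal half-lines, along which $u\to u_+$ by Lemma~\ref{cauchy}, so
$u^n=u_+$.

If every $U_i$ is constant, then $\Var u(\cdot,T)\to0$ as $T\to\infty$.  Apply
Lemma~\ref{cauchy} backward from the line $t=T$, with $K$ a neighborhood of $u_-$,
and let $T\to\infty$.  We find $u\equiv u_-$.
\end{proof}

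\section{Shock-free solutions with equal end states}

A rarefaction occupies a region whose width grows linearly in time.  With
equal end states there is not enough energy for this.

\begin{lemma}
\label{nofan}
Let $\cO$ be a relatively compact neighborhood of $\bar u$ in $\Omega_0$, with
speeds given by \eqref{cutoff}.  Suppose that $u_\pm=\bar u$, that there is an
energy at $\bar u$, and that the $i$-th field is nonlinear at $\bar u$.  Then
$U_i\equiv\bar u$ on any outgoing $i$-wave from $\bar u$.
\end{lemma}

\begin{proof}
Take $M>\max_j\sup|\lambda_j|$.  By Lemma~\ref{cauchy}, $u(\pm Mt,t)\to\bar u$ as
$t\to\infty$.  Normalize $q(\bar u)=0$ and integrate $\eta(u)_t+q(u)_x=0$ over the
triangle $|x|\le Mt\le MT$.  This gives
\beq
\begin{split}
  \int_{-MT}^{MT}\eta(u(x,T))\,dx
  &=\int_0^T(M\eta-q)(u(Mt,t))\,dt\\
  &\quad+\int_0^T(M\eta+q)(u(-Mt,t))\,dt=o(T).
\end{split}
\label{oT}
\eeq
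If $U_i$ is not constant, it covers an arc of the wave curve with endpoint
$\bar u$.  The continuous non-decreasing function $\lambda_i(U_i)$ is then not
constant, so there are labels $a<b$ in the wave with
\[
  \lambda_i(\bar u)<\lambda_i(U_i(a))<\lambda_i(U_i(b)).
\]
On $[a,b]$ we have $U_i\ne\bar u$, and so $\eta(U_i)$ has a positive lower bound.
By Lemma~\ref{strip}(b), so does $\eta(u)$ on the strip $a\le X_i\le b$ at large
times.  This strip eventually lies in $|x|<Mt$ and its width grows linearly,
contradicting \eqref{oT}.
\end{proof}

\begin{thm}
\label{john}
Let $\bar u\in\Omega_0$, and suppose that \eqref{energy} holds.  If every field
is nonlinear at $\bar u$, then any shock-free solution whose data have finite
variation and tend to $\bar u$ at $\pm\infty$ is identically $\bar u$.  If some
field is not nonlinear at $\bar u$, there is a nonconstant smooth shock-free
solution with $u_0-\bar u$ compactly supported.
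\end{thm}

\begin{proof}
Let $\cO$ be a small ball about $\bar u$.  By Lemma~\ref{nofan}, the outgoing
$1$-wave is constant, so it terminates with $u^1=\bar u$.  The lemma then applies
to the outgoing $2$-wave, and so on.  All $n$ waves terminate and are constant,
and Lemma~\ref{cover} shows that $u\equiv\bar u$.

Conversely, suppose that $\lambda_i$ is constant on an arc $\Gamma([0,s_0])$ of an
$i$-wave curve with $\Gamma(0)=\bar u$.  Then
$u=\Gamma(\sigma(x-\lambda_i(\bar u)\,t))$ is a solution for every
$\sigma\in C_c^\infty(\R;[0,s_0])$.
\end{proof}

\section{Shock-free solutions with general end states}

In this section $\cO=\Omega_0=\Omega$, and no energy is assumed.

\begin{lemma}
\label{term}
If the $i$-th field is nonlinear, an outgoing $i$-wave traverses a rarefaction
arc monotonically.  If the field is nonlinear or material, the wave terminates
provided $U_i(I_i)$ is relatively compact in $\Omega$.
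\end{lemma}

\begin{proof}
Write $U_i=\Gamma\circ\sigma$, and first let the field be nonlinear.  If
$\sigma(a)=\sigma(b)$, then the monotone function $\lambda_i(U_i)$ is constant on
$[a,b]$.  So $\lambda_i$ is constant on $\Gamma(\sigma([a,b]))$, which forces
$\sigma$ to be constant on $[a,b]$.  A continuous function whose level sets are
intervals is monotone, so we may assume that $\sigma$ is non-decreasing.  On the
range of $\sigma$, the function $\lambda_i\circ\Gamma$ is non-decreasing and not
constant on any interval.  Hence it is strictly increasing.

Suppose that $U_i(I_i)$ is relatively compact and $\sigma$ is unbounded.  Then
$\lambda_i(\Gamma(s))$ converges as $s\to\infty$.  Along some sequence
$s_k\to\infty$, the arcs $\Gamma([s_k,s_k+1])$ converge to an arc of a wave curve
in $\Omega$.  On this arc $\lambda_i$ is constant, which is impossible.  So
$\sigma$ is bounded and the wave terminates.

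If the field is material, lower semicontinuity gives
\beq
  \Var_{I_i}S(U_i)\le\liminf_{t\to\infty}\Var S(u(\cdot,t))=\Var S(u_0)<\infty .
\label{varS}
\eeq
Since $|DS\,r_i|$ is bounded below on compact sets, $U_i$ has finite variation,
and again the wave terminates.
\end{proof}

\begin{thm}
\label{structure}
Let \eqref{sys} be strictly hyperbolic in $\Omega$, with each field nonlinear or
material.  Let $u$ be a shock-free solution whose data have finite variation.
Then exactly one of the following holds.
\begin{enumerate}[(a)]
\item The range of $u$ is relatively compact in $\Omega$,
\[
  \sup_{t\ge0}\Var u(\cdot,t)<\infty,\com{and} Q(\R\times[0,\infty))<\infty .
\]
There is a shock-free Riemann solution $\cR$ from $u_-$ to $u_+$ such that
$u(x,t)-\cR(x/t)\to0$ as $t\to\infty$, uniformly for $x/t$ outside any
neighborhood of the speeds of the material fields in $\cR$.
\item For some $i$, the outgoing waves $1,\dots,i-1$ terminate, and the states of
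the outgoing $i$-wave lie in no compact subset of $\Omega$.
\end{enumerate}
Conversely, every shock-free Riemann solution arises in (a) from some smooth
data which are constant near $\pm\infty$.
\end{thm}

\begin{proof}
Clearly (a) and (b) exclude each other.  If (b) fails, then by Lemma~\ref{term}
all $n$ waves terminate, and their arcs form a shock-free Riemann solution $\cR$.
It ends at $u_+$ by Lemma~\ref{cover}.

For $t\ge T$, with $T$ large, the three bounds in (a) follow from the covering in
Lemma~\ref{cover}, together with Lemma~\ref{strip}(b) and \eqref{QV}.  For
$t\le T$, Lemma~\ref{cauchy} controls the two tails.  What remains is a compact
set, on which $u$ is $C^1$.

On the strip $a_i\le X_i\le b_i$, both $u-U_i(X_i)$ and
$x/t-\lambda_i(U_i(X_i))$ tend to zero uniformly.  For a nonlinear field this gives
the asserted convergence, because $\cR(\lambda_i(U_i))=U_i$.  For a material field
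it shows that $x/t$ approaches an excluded speed.  On $W^i$, the state is within
$C\delta$ of $u^i$.  Also $x/t$ lies between the slopes of the two sides, and so
is within $C\delta+o(1)$ of the interval
$(\lambda_i(u^i),\lambda_{i+1}(u^i))$ on which $\cR=u^i$; here
$\lambda_0=-\infty$ and $\lambda_{n+1}=\infty$.  Letting $t\to\infty$ and then
$\delta\to0$ completes the proof of (a).

For the converse, take smooth data which run monotonically through the $n$ arcs
on $n$ successive disjoint intervals, and are constant elsewhere.  On the $i$-th
interval $\lambda_i(u_0)$ is non-decreasing, so
$u(x+t\,\lambda_i(u_0(x)),t)=u_0(x)$ defines a smooth simple wave for all $t\ge0$.
These waves never meet, since $\lambda_i(u^i)<\lambda_{i+1}(u^i)$.
\end{proof}

\begin{cor}
\label{loop}
Let the system be strictly hyperbolic with all fields nonlinear.  A nonconstant
shock-free solution with relatively compact range and $u_\pm=\bar u$ exists if
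and only if there is a nonconstant shock-free Riemann solution from $\bar u$ to
itself.
\end{cor}

\begin{proof}
If the Riemann solution in Theorem~\ref{structure}(a) is constant, then so is
every $U_i$, and $u$ is constant by Lemma~\ref{cover}.  The other direction is the
converse part of the theorem.
\end{proof}

\section{Systems with One Contact Field}

\subsection{Compactly supported data}

Here, as in Theorem~\ref{john}, strict hyperbolicity is not required on all of
$\Omega$.

\begin{thm}
\label{contact}
Let $\bar u\in\Omega_0$ and suppose that \eqref{energy} holds.  Suppose that the
$k$-th field is material, that its wave curve $\cC$ through $\bar u$ is complete,
and that all other fields are nonlinear at $\bar u$.  If $u$ is shock-free and
$u_0=\bar u$ outside $[a,b]$, then $u_0$ takes values in $\cC$ and
$u(x,t)=u_0(x-\lambda_k(\bar u)\,t)$.
\end{thm}

\begin{proof}
The function $S$ is strictly monotone on $\cC$.  Let $\cC'$ be the compact arc on
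which it takes the values of $S(u_0)$.  Let $\cO$ be a relatively compact
neighborhood of $\cC'$ in $\Omega_0$, and let $K\subset\cO$ be a compact
neighborhood of $\cC'$.

By Lemma~\ref{cauchy}, $u=\bar u$ on $\{X_1\le a\}$.  Suppose that $u=\bar u$ on
$\{X_i\le a\}$ for some $i<k$.  By Lemma~\ref{nofan}, $U_i=\bar u$ from $a$ up to
the first label which is not quiet.  Lemma~\ref{wedge} then applies at $P=(a,0)$
with arbitrarily small $\delta$, and shows that $u=\bar u$ on $\{X_{i+1}\le a\}$.
By induction and reflection,
\[
  u=\bar u\com{on}\{X_k\le a\}\cup\{X_k\ge b\}.
\]
In particular, the $k$-characteristics $a$ and $b$ are parallel lines.

Suppose that some $k$-label in $[a,b]$ is not quiet, and let $\beta$ be the first.
On $[a,\beta)$, the function $U_k$ takes values in $\cC'$, and it has finite
variation as in \eqref{varS}.  Lemma~\ref{wedge}, applied at a label near $\beta$,
gives a wedge of unbounded width contained in $\{a\le X_k<\beta\}$.  This is
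impossible between two parallel lines.  So all of $[a,b]$ is quiet.

Divide $[a,b]$ into finitely many intervals on which $\Var U_k<\delta_0$.  By
Lemma~\ref{strip}(b), each corresponding strip has $V<\delta_0$ at large times.
Suppose that $u$ is eventually constant along the left side of one of these
strips.  Lemma~\ref{triangle}, with $\epsilon=0$, then shows that $m_j=0$ for all
$j\ne k$ in that strip at large times.  So $u$ is eventually constant along its
right side also.  Starting from the label $a$, we conclude that $u_x$ is
everywhere parallel to $r_k$ for large $t$.  Hence, for large $t$, the solution
coincides with a traveling wave having values in $\cC'$ and speed
$\lambda_k(\bar u)$.

Let $t_0$ be the first time from which the two coincide.  If $t_0>0$, then $u$
takes values in $K$ for $t$ near $t_0$.  There the system is strictly hyperbolic,
and uniqueness of $C^1$ solutions~\cite{Daf}, applied backward in time,
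contradicts the choice of $t_0$.  So $t_0=0$.
\end{proof}

\paragraph{Coplanar magnetohydrodynamics}
In a Lagrangian frame the equations are
\begin{gather*}
  \tau_t=v_x,\qquad v_t+(p+\tfrac12B^2)_x=0,\qquad S_t=0,\\
  (v_\perp)_t=B_0\,B_x,\qquad(\tau B)_t=B_0\,(v_\perp)_x ,
\end{gather*}
where $\tau$ is the specific volume, $(v,v_\perp)$ the velocity, $(B_0,B)$ the
magnetic field, and $S$ the entropy.  We take $B_0\ne0$ constant and
\beq
  p=e^{S/c_v}\,\tau^{-\gamma},\qquad\gamma>1 .
\label{gas}
\eeq
The total energy is strictly convex in $(\tau,v,v_\perp,\tau B,S)$.  Where $B\ne0$,
the system is strictly hyperbolic and the fast and slow fields are genuinely
nonlinear.  The middle field is material, and on its wave curves $p$, $v$,
$v_\perp$ and $B$ are constant while $S$ is arbitrary.  By
Theorem~\ref{contact}, every nonstationary compactly supported perturbation of a
state with $B\ne0$ breaks down.  This holds even if $B$ changes sign in the data,
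so that genuine nonlinearity is lost.

\subsection{The compressible Euler equations}

For classical solutions, the Lagrangian equations of a gas obeying \eqref{gas}
are
\beq
  v_t+p_x=0,\qquad p_t+c^2\,v_x=0,\qquad S_t=0,
\label{euler}
\eeq
with $c^2=\gamma p/\tau$, on $\Omega=\{(v,p,S):p>0\}$.  The fields with speeds
$\pm c$ are genuinely nonlinear, and the field with speed $0$ is material.  The
Riemann problem produces a vacuum exactly when the vacuum condition
of~\cite{CY} holds, which in these variables reads
\beq
  v_+-v_-\ge\frac2{\gamma-1}\,(c_-\tau_-+c_+\tau_+).
\label{vac}
\eeq

\begin{thm}
\label{eulerthm}
Consider a shock-free solution of \eqref{euler} whose data have finite variation.
\begin{enumerate}[(i)]
\item If \eqref{vac} holds, then $\inf p=0$.  If \eqref{vac} fails, then
alternative (a) of Theorem~\ref{structure} holds.  In particular, the density then
has a positive lower bound independent of time, and the Riemann solution for the
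end states contains no shock.
\item If $v_0-\bar v$ and $p_0-\bar p$ lie in $L^2(\R)$ for some constants
$\bar v$ and $\bar p$, then $v\equiv\bar v$ and $p\equiv\bar p$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Along the outgoing $1$-wave, $p$ decreases while $S$ and
$v+2c\tau/(\gamma-1)$ are constant.  So this wave terminates unless $p\to0$ along
it.  If it terminates, so does the $2$-wave, on which $v$ and $p$ are constant and
$S$ is bounded.  Along the $3$-wave $p$ increases.  It stays bounded, because by
Lemma~\ref{cauchy} the $3$-characteristics far to the right have bounded speed,
and they cannot be overtaken.  So the $3$-wave terminates too.

Thus if (a) fails, then $p\to0$ along the $1$-wave leaving $u_-$.  By reflection,
the same is true along a $3$-wave arriving at $u_+$.  Let $\Phi$ be the Eulerian
position, so that $\Phi_x=\tau>0$ and $\Phi_t=v$.  Along a quiet characteristic of
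speed $\pm c$, the ratio $\Phi/t$ tends to the limiting value of $v\pm c\tau$.
Any quiet $1$-characteristic eventually lies to the left of any quiet
$3$-characteristic, so
\[
  (v-c\tau)(U_1(a))\le(v+c\tau)(U_3(b))
\]
for all quiet labels $a$ and $b$.  Letting $p\to0$ along both waves, we have
$c\tau\to0$, and we obtain \eqref{vac}.  On the other hand, if (a) holds, the
Riemann solution has a positive middle pressure, and \eqref{vac} fails.

(ii) We may take $\bar v=0$, and we set $w=(v,p-\bar p)$.  Since $w=0$ at both
ends, \eqref{vac} fails and (a) holds.  The velocity increases strictly across a
nontrivial rarefaction, so both rarefactions are trivial.  By Lemmas~\ref{cover}
and~\ref{strip}(b),
\beq
  \sup_x|w(x,t)|\to0\com{as}t\to\infty .
\label{decay}
\eeq
All states lie in a compact box in $\Omega$, on which the constants below depend.
Write $\bar\tau=\tau(\bar p,S)$.  The acoustic energy
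\[
  \eta=\tfrac12v^2-\int_{\bar\tau}^{\tau}\big(p(\tau',S)-\bar p\big)\,d\tau'
\]
is comparable to $|w|^2$ and satisfies $\eta_t+(v\,(p-\bar p))_x=0$.  Its flux is
bounded by $C\eta$, so $E=\int\eta\,dx$ is finite and independent of time.  We must
show that $E=0$.

We first prove a Morawetz-type estimate.  We have
\[
  \big(v\,(\tau-\bar\tau)\big)_t=G_x-G_S\,S_x,\com{where}
  G=\tfrac12v^2-\int_{\bar p}^p\big(\tau(p',S)-\bar\tau\big)\,dp' .
\]
The function $G$ is comparable to $|w|^2$, and $|G_S|\le C_1G$.  With the bounded
weight $h(x)=\exp\big(2C_1\int_{-\infty}^x|S_x|\big)$, we get
\[
  \frac d{dt}\int h\,v\,(\tau-\bar\tau)\,dx\le-C_1\int h\,|S_x|\,G\,dx .
\]
The integral on the left is bounded in absolute value by $CE$.  Therefore
\beq
  \int_0^\infty\!\!\int|S_x|\,|w|^2\,dx\,dt<\infty .
\label{mor}
\eeq

Next we use oscillatory entropies, obtained by separating variables as
in~\cite{Lax71}.  For $\kappa\ge1$, let $\phi(p,S)$ and $\psi(p,S)$ solve
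\beq
  \phi_p=-\kappa\,c^{-2}\,\psi,\quad\psi_p=\kappa\,\phi,\qquad
  (\phi,\psi)=(1,0)\ \text{ at }p=\bar p,
\label{ode}
\eeq
and put $\eta_\kappa=\kappa^{-2}(1-\phi\cos\kappa v)$.  By \eqref{euler},
\beq
  (\eta_\kappa)_t+\big(\kappa^{-2}\,\psi\sin\kappa v\big)_x
  =\kappa^{-2}\,\psi_S\,S_x\,\sin\kappa v .
\label{etak}
\eeq
For any nonzero solution of the differential equations in \eqref{ode}, the
logarithmic derivative of $\phi^2+c^{-2}\psi^2$ is bounded independently of
$\kappa$.  Hence the solution operator is uniformly bounded.  Integrating
\eqref{ode}, and applying Duhamel's formula to its $S$-derivative, we find
\[
  |\phi|+|\psi|\le C,\quad|\psi|+|\psi_S|\le C\kappa\,|p-\bar p|,\quad
  |1-\phi|\le C\kappa^2\,|p-\bar p|^2 .
\]
So the density and flux in \eqref{etak} are bounded by $C|w|^2$, and the source by
$C|S_x||w|^2$, with $C$ independent of $\kappa$.

For fixed $\kappa$, Taylor expansion gives $\eta_\kappa=\eta+O(|w|^3)$.  By
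\eqref{decay}, $\int\eta_\kappa\,dx\to E$ as $t\to\infty$.  Integrating \eqref{etak}
over $t\ge T$ thus yields
\[
  E\le\int\eta_\kappa(x,T)\,dx+C\int_T^\infty\!\!\int|S_x|\,|w|^2\,dx\,dt .
\]
Since $|\eta_\kappa|\le C\min(\kappa^{-2},|w|^2)$, the first term tends to zero as
$\kappa\to\infty$.  By \eqref{mor}, the second then tends to zero as $T\to\infty$.
Hence $E=0$.
\end{proof}

\section{Examples of shock-free solutions}

We finish by showing that John's hypotheses alone do not imply breakdown for
large data.  By the converse part of Theorem~\ref{structure}, it suffices to find
a closed chain of rarefactions.  Such a chain yields a nonconstant global smooth
solution whose data equal a single constant outside a bounded interval.

\paragraph{A system of two conservation laws}
On $\Omega=\mathbb C\setminus\{0\}$, consider
\[
  z_t+f(z)_x=0,\qquad f(z)=\ii/\bar z ,
\]
where the bar now denotes complex conjugation.  Since
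$Df(z)\,\zeta=-\ii\,\bar\zeta/\bar z^2$, the eigenvalues are
$\lambda_1=-|z|^{-2}$ and $\lambda_2=|z|^{-2}$, with eigenvectors $(1+\ii)\,z$ and
$(-1+\ii)\,z$.  Each eigenvalue has positive derivative along its eigenvector, so
the system is strictly hyperbolic and genuinely nonlinear throughout $\Omega$.  The
arcs
\[
  z=e^{(1+\ii)s}\com{and}z=-e^{\pi}\,e^{(-1+\ii)s},\qquad0\le s\le\pi,
\]
are a $1$-rarefaction from $1$ to $-e^\pi$ and a $2$-rarefaction from $-e^\pi$ back
to $1$.  This system is isothermal gas dynamics written in the variable
$z=\sqrt\tau\,e^{\ii v/2}$, which records the velocity only modulo $4\pi$.  The
kinetic energy is not a function of $z$.

\paragraph{A system on $\R^3$}
If conservation form is not required, as in~\cite{John}, the state space can be
all of $\R^3$.  Write $u=(u_1,u_2,\theta)$, and define $A(u)$ by the eigenvectors
\[
  (0,0,-1),\qquad(\cos\theta,\sin\theta,1),\qquad(-\sin\theta,\cos\theta,1),
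\]
with respective eigenvalues $-4-\arctan\theta$, $\arctan\theta$ and
$4+\arctan\theta$.  The ranges of these eigenvalues are disjoint, and all three
fields are genuinely nonlinear.  A $1$-rarefaction which lowers $\theta$ by $2\pi$,
followed by a $2$-rarefaction along one full turn of a helix, returns to the
starting state.

By Corollary~\ref{loop}, when all fields are nonlinear and solutions remain in a
compact set of states, such closed chains are the only obstruction to extending
John's theorem to large data.

\end{document}
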